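\documentclass[11pt,a4paper,notitlepage]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Ad}{\mathop{\mathrm{Ad}}\nolimits}
\newcommand{\diag}{\mathop{\mathrm{diag}}\nolimits}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Invariable generation of linear groups over the rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A group is \emph{invariably generated} if no proper subgroup meets all of its conjugacy classes. We prove that $SL_2(\Q)$ is invariably generated. More generally, let $G$ be a simply connected, absolutely almost simple algebraic group over $\Q$ with a rational long root element, for instance a quasi-split group. We prove that $G(\Q)$ is invariably generated, and that so is every Zariski dense subgroup which contains a long root element and is not discrete in $G(\R)$. This covers all subgroups of finite index in $G(\Z[1/m])$ for $m\ge2$. In real rank one, non-discreteness is also necessary. In particular, the question of Kantor, Lubotzky and Shalev about $SL_n(\Q)$ has a positive answer for every $n\ge2$.
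\end{abstract}

\section{Introduction}
In Galois theory and elsewhere, elements of a group often come to us only up to conjugacy, and we would like to know whether they still generate the group. For finite permutation and linear groups, Tracey \cite{Tracey} has bounded the number of elements that are needed. This paper is about infinite linear groups, where the first question is whether any set of elements is enough.

\begin{Definition} Let $\Gamma$ be a group.
\begin{enumerate}[(a)]
\item A subset $X$ \emph{invariably generates} $\Gamma$ if $\langle x^{g(x)} : x\in X\rangle=\Gamma$ for every function $g:X\to\Gamma$.
\item We call $\Gamma$ \emph{invariably generated}, or \emph{IG}, if some subset invariably generates it, and \emph{FIG} if some finite subset does.
\end{enumerate}
\end{Definition}

Thus $\Gamma$ is IG if and only if no proper subgroup meets every conjugacy class. Equivalently, every transitive action of $\Gamma$ on more than one point has a derangement.

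\subsection{Warnings}
By a theorem of Jordan, a proper subgroup of finite index always misses some conjugacy class. The whole difficulty therefore lies with subgroups of infinite index, and these can meet every class. Examples are the upper triangular subgroup of $SL_n(\C)$ and certain subgroups of non-abelian free groups \cite{Wie}. In particular, $SL_2(\Z)$ is not IG.

One should also not expect a bound on the number of generators. A linear group is FIG only if it is virtually soluble \cite[Theorem 1.1]{KLS2}, so the groups in Theorems \ref{SLTheorem} and \ref{MainTheorem} below are not FIG.

\subsection{History, motivation and main results}
Wiegold \cite{Wie} studied IG groups in the language of derangements, and showed that virtually soluble groups are IG. The terminology is due to Dixon \cite{Dix}, and the general theory for finite groups to Kantor, Lubotzky and Shalev \cite{KLS1}. In \cite{KLS2} the same authors turned to infinite linear groups. They asked whether $SL_n(\Q)$ is IG (Problem 7), and whether every IG linear group is virtually soluble (Problem 8). Both questions are repeated in \cite{GN}, the first for all $n\ge2$.

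The later work on linear groups has given negative results. Gelander \cite{Gel} proved that non-elementary convergence groups are not IG, and Gelander and Meiri \cite{GM} found higher rank arithmetic groups which are not IG. The positive examples, such as Thompson's group $F$ \cite{GGJ} and the groups in \cite{GL,Min}, come from outside the linear world. Our first result answers Problem 7.

\begin{Theorem}\label{SLTheorem}
The group $SL_2(\Q)$ is invariably generated. So is $SL_n(R)$, for every $n\ge2$ and every subring $R\ne\Z$ of $\Q$.
\end{Theorem}

The finitely presented group $SL_2(\Z[1/2])$ then gives a negative answer to Problem 8. Theorem \ref{SLTheorem} is a special case of a result that covers every Lie type. From now on, $G\le SL_n$ denotes a connected, simply connected, absolutely almost simple algebraic group over $\Q$, and $\g$ denotes its Lie algebra over $\Q$.

\begin{Definition} An element $X\in\g$ is a \emph{long root element} if it is conjugate under $G(\C)$ to a non-zero vector in a long root space. (If there is only one root length, then all roots are long.) We then also call $\exp X$ a long root element of $G(\Q)$.
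\end{Definition}

In $SL_n$ these are the transvections. They exist in every quasi-split group, in the special unitary group of every isotropic hermitian form over a quadratic field, and in the spin group of every quadratic form of dimension at least $5$ and Witt index at least $2$.

\begin{Theorem}\label{MainTheorem}
Let $\Gamma\le G(\Q)$ be Zariski dense. Suppose that $\Gamma$ contains a long root element, and that $\Gamma$ is not discrete in $G(\R)$. Then $\Gamma$ is invariably generated.

In particular, if $G(\Q)$ contains a long root element, then $G(\Q)$ is invariably generated, and so is every subgroup of finite index in $G(\Z[1/m])$, for $m\ge2$.
\end{Theorem}

We do not assume that $\Gamma$ is finitely generated, that it has torsion, or that $G$ has rank at least two. In rank one we obtain a characterisation.

\begin{Theorem}\label{RankOneTheorem}\leavevmode
\begin{enumerate}
\item Suppose that $G(\R)$ has real rank one, and that $\Gamma\le G(\Q)$ is Zariski dense and contains a long root element. Then $\Gamma$ is IG if and only if it is not discrete in $G(\R)$.
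\item A subgroup of $SL_2(\Q)$ which contains a non-trivial unipotent element is IG if and only if it is virtually soluble or is not discrete in $SL_2(\R)$.
\end{enumerate}
\end{Theorem}

For example, a Picard modular group in $SU(n,1)$ is not IG, but it becomes IG as soon as one prime is inverted. Our methods say nothing about the groups $G(\Z)$ of higher rank, about other number fields, or about groups with no rational long root element.

The main tool is the following arithmeticity criterion.

\begin{Theorem}\label{ArithTheorem}
Let $H\le G(\Q)$ be Zariski dense. Suppose that $H$ contains a long root element, and that $H$ is not discrete in $G(\R)$. Then $H$ contains a subgroup of finite index in $G(\Z[1/p])$, for some prime $p$.
\end{Theorem}

Statements of this kind are predicted by the Greenberg--Shalom hypothesis. For groups generated by two parabolic matrices, Brody, Fisher, Mj and van Limbeek \cite{BFML} derive one from that hypothesis. Such groups were first studied in \cite{LU}; see \cite{KK,NB} for unconditional results for special parameters.

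\subsection{Strategy for the proofs and layout of the paper}
Suppose that $H$ meets every conjugacy class of $\Gamma$. Then $H$ is Zariski dense, and it contains both a long root element and an irrational rotation. So Theorem \ref{ArithTheorem} applies to $H$ as well as to $\Gamma$. It follows that $H$ has finite index in $\Gamma$, and Jordan's theorem finishes the proof.

To prove Theorem \ref{ArithTheorem}, we find two long root elements of $H$ which generate a dense subgroup $\Delta$ of a copy of $SL_2(\R)$. We count the elements of $\Delta$ of bounded norm and denominator at most $x$; there are $x^{h+o(1)}$ of them, for some $h>0$. Multiplying such an element on both sides by integral matrices leaves its denominator unchanged, but changes its position in the Bruhat--Tits trees. We show that one can prescribe the first steps of this position, keep the norm bounded, and lose almost no elements. This forces $h\ge2$. A pigeonhole argument then shows that a unipotent subgroup of $\Delta$ is not discrete, and we propagate this through $G$.

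Four earlier ideas are used. The flattening method is due to Bourgain and Gamburd \cite{BG}. The second moment estimate in Lemma \ref{Marstrand} is modelled on Kaufman's proof of Marstrand's projection theorem \cite{Kauf}. Lemma \ref{Cantor} is an explicit form of Beardon's observation \cite{Bear} that a parabolic element pushes the critical exponent above $\frac12$. The passage from one root group to an arithmetic group follows the pattern of Venkataramana \cite{Ven1}.

Section \ref{PrelimSection} contains preliminaries. Sections \ref{CountSection} and \ref{SmallSection} deal with $\Delta$. We prove Theorem \ref{ArithTheorem} in Section \ref{ArithSection}, and the other theorems in Section \ref{ProofSection}.

\medskip
\noindent{\bf Notation:} We write $A\ll B$ for $A=O(B)$, and $A\asymp B$ when $A\ll B\ll A$. Logarithms are to base $2$. For a subring $R$ of $\Q$ we put $G(R):=G(\Q)\cap SL_n(R)$, and similarly for subgroups of $G$. We set
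$$u^+(t):=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad u^-(t):=\begin{pmatrix}1&0\\t&1\end{pmatrix}.$$
The operator norm of a real matrix is $\|g\|$, and $B_R:=\{g\in SL_2(\R):\|g\|\le R\}$. The image of a measure $\mu$ under inversion is $\check\mu$.

\section{Preliminary results}\label{PrelimSection}
\subsection{The group $SL_2(\R)$ and the projective line}
We have $B_R^{-1}=B_R$ and $B_RB_{R'}\subseteq B_{RR'}$. The Haar measure of $B_R$ is $O(R^2)$, so $B_R$ is covered by $O(R^2)$ left translates, or right translates, of $B_{\sqrt2}$.

On $\PP(\C)$ we use the metric $d(\xi,\xi'):=|\det(v,v')|$, where $v$ and $v'$ are unit vectors spanning $\xi$ and $\xi'$. An element of $B_R$ changes distances by a factor of at most $R^2$. For $g\in SL_2(\R)$, let $\theta(g)\in\PP(\R)$ be the line spanned by the longer column of $g$ (the second, in case of a tie).

\begin{Lemma}\label{Flags} For $g,g',u\in SL_2(\R)$ we have
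$$d(\theta(g),u\theta(g'))\le\frac{2\|u\|\,\|g^{-1}ug'\|}{\|g\|\,\|g'\|}.$$
\end{Lemma}
\begin{proof} Let $ge_i$ and $g'e_j$ be the longer columns. Then $|ge_i|\ge\|g\|/\sqrt2$ and $|ug'e_j|\ge\|g'\|/(\sqrt2\|u\|)$. Also $\det(ge_i,ug'e_j)=\det(e_i,g^{-1}ug'e_j)$.\end{proof}

\begin{Lemma}\label{Marstrand} Let $\delta>\frac12$ and $0<\rho<1$. Let $\theta,\theta'$ be independent random points of $\PP(\R)$, each of which lies in any given ball of radius $t\ge\rho$ with probability at most $Lt^\delta$. Then
$$\int_{B_3}\Pr\big(d(\theta,u\theta')\le\rho\big)^2\,du\ll L^2\rho^2,$$
where the implied constant depends only on $\delta$.
\end{Lemma}
\begin{proof} Take independent copies $(\theta_1,\theta_1')$ and $(\theta_2,\theta_2')$ of $(\theta,\theta')$. The integral is the expected measure of the set $\Omega$ of those $u\in B_3$ with $d(\theta_i,u\theta_i')\le\rho$ for $i=1,2$. Put $t:=\max\{\rho,d(\theta_1',\theta_2')\}$. Then $\Omega$ is empty unless $d(\theta_1,\theta_2)\ll t$.

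We claim that $\Omega$ has measure $O(\rho^2/t)$. After a rotation, $\theta_1'$ and $\theta_2'$ are spanned by $(1,0)$ and $(\cos\tau,\sin\tau)$. Write $u=k\left(\begin{smallmatrix}a&b\\0&1/a\end{smallmatrix}\right)$, with $k$ a rotation and $a>0$. On $B_3$ we have $a\asymp1$ and $b=O(1)$, and Haar measure is comparable to $dk\,da\,db$. The first condition confines $k$ to a set of measure $O(\rho)$. This proves the claim if $t=\rho$.

Otherwise $t=|\sin\tau|$. Fix $k$. The angle between $k^{-1}u\theta_2'$ and the first axis has sine of size $\asymp t$, and its cotangent is $a^2\cot\tau+ab$. So the second condition confines this number to an interval of length $O(\rho/t^2)$. If $t$ is below a suitable absolute constant, then its derivative in $a$ has constant sign and size $\gg1/t$, so for each $b$ we confine $a$ to an interval of length $O(\rho/t)$. If not, then for each $a$ we confine $b$ to an interval of length $O(\rho)$. The claim follows.

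The event that $T\le t<2T$ and $d(\theta_1,\theta_2)\ll T$ has probability $O(L^2T^{2\delta})$. Summing $L^2\rho^2T^{2\delta-1}$ over $T=2^i\rho\le1$ gives the result.\end{proof}

We will use the following case of the flattening lemma of Benoist and de Saxc\'e \cite{BdS}, in its non-compact form. Here $P_\eta$ is the uniform probability density on the ball of radius $\eta$ about the identity, and $J^{(\rho)}$ is the $\rho$-neighbourhood of $J$.

\begin{Theorem}[{\bf\cite{BIS}, Lemma 4.1}]\label{Flatten} For all $\alpha,\kappa>0$ there is $\gamma>0$ with the following property. Let $\Omega\subseteq PSL_2(\R)$ be compact, let $\eta$ be sufficiently small, and let $\mu$ be a symmetric probability measure on $\Omega$. Suppose that $\|\mu*P_\eta\|_2\ge\eta^{-\alpha}$, and that
$$(\mu*\mu)(J^{(\rho)})\le\eta^{-\gamma}\rho^\kappa$$
for all $\rho\ge\eta$ and all proper closed connected subgroups $J$. Then $\|\mu*\mu*P_\eta\|_2\le\eta^\gamma\|\mu*P_\eta\|_2$.
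\end{Theorem}

\subsection{Algebraic groups}\label{AlgSection}
In this section we assume that $\g$ contains a long root element, so that $G$ is isotropic over $\Q$. We begin with three known theorems.

\begin{Theorem}[{\bf\cite{Vas,Lie,Rag,Ven2}}]\label{RV} Let $p$ be a prime, and let $U^+$ and $U^-$ be the unipotent radicals of two opposite minimal parabolic $\Q$-subgroups of $G$. Any subgroup of $G(\Q)$ which contains subgroups of finite index in $U^+(\Z[1/p])$ and $U^-(\Z[1/p])$ contains a subgroup of finite index in $G(\Z[1/p])$.
\end{Theorem}

\begin{Theorem}[{\bf\cite{PR1,PR2}}]\label{Generic} Let $F$ be a number field, and let $\Gamma\le G(F)$ be finitely generated and Zariski dense. Then $\Gamma$ has an element which generates a Zariski dense subgroup of a maximal torus $T$, such that the image of $\mathrm{Gal}(\overline F/F)$ in the automorphism group of the character group of $T$ contains the Weyl group of $G$.
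\end{Theorem}

\begin{Theorem}[{\bf\cite{Pra} and \cite{PlR}, Chapter 7}]\label{Open} Let $q$ be a prime. Every proper open subgroup of $G(\Q_q)$ is compact, and every proper normal subgroup is central. The closure of $G(\Z)$ in the group $G(\mathbb A_f)$ of finite adelic points is open.
\end{Theorem}

Next we recall the standard structure attached to a long root element $X\in\g$. There is a $\Q$-homomorphism $\varphi:SL_2\to G$ with $\varphi(u^+(t))=\exp tX$. Define $X^-$ by $\varphi(u^-(t))=\exp tX^-$, and put $a(t):=\varphi(\diag(t,t^{-1}))$. The weight spaces of $a$ give a grading $\g=\g_{-2}\oplus\dots\oplus\g_2$, with $\g_2=\Q X$. The stabiliser of the line $\Q X$ is a parabolic subgroup, and its unipotent radical $U_X$ has Lie algebra $\g_1\oplus\g_2$.

Scale the Killing form $\beta$ so that $\beta(X,X^-)=1$. Then $[X,[X,Y]]=-2\beta(X,Y)X$ for all $Y\in\g$. Call a long root element $Y$ \emph{opposite} to $X$ if $\beta(X,Y)\neq0$. We will use two facts.
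\begin{enumerate}[(L1)]
\item By the Bruhat decomposition, the long root elements opposite to $X$ are the elements $Y=z\Ad(u)X^-$, with $z=\beta(X,Y)\in\Q^\times$ and $u\in U_X(\Q)$. The element $u$ is unique, and is a regular function of $Y$. The homomorphism $\varphi_Y:=u\varphi u^{-1}$ sends $u^+(t)$ to $\exp tX$, and $u^-(zt)$ to $\exp tY$.
\item If a long root element $Y$ is not opposite to $X$, then $[X,Y]$ commutes with $X$ and $Y$. So $X$ and $Y$ generate the Lie algebra of a unipotent $\Q$-subgroup.
\end{enumerate}

\begin{Definition} Fix $H\le G(\Q)$ and a prime $p$. A nilpotent element $N\in\g$ is \emph{full} if $\exp tN\in H$ for all $t$ in some non-zero ideal of $\Z[1/p]$.
\end{Definition}

\begin{Lemma}\label{Full} Let $V$ be a unipotent $\Q$-subgroup of $G$ whose Lie algebra is generated by full elements. Then $H\cap V(\Z[1/p])$ has finite index in $V(\Z[1/p])$, and every rational element of the Lie algebra of $V$ is full.
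\end{Lemma}
\begin{proof} Let $(V_i)$ be the lower central series of $V$. The image of $V_i(\Z[1/p])$ in the vector space $(V_i/V_{i+1})(\Q)$ lies in a $\Z[1/p]$-lattice. Iterated commutators are multilinear modulo $V_{i+1}$, so the image of $H\cap V_i(\Z[1/p])$ contains a $\Z[1/p]$-lattice of full rank. This proves the first claim. The second follows, because a subgroup of finite index contains all $j$th powers, for some $j\ge1$.\end{proof}

\section{Groups generated by two parabolic matrices}\label{CountSection}
The purpose of this section and the next is to prove the following.

\begin{Theorem}\label{Parabolic} Let $z\in\Q$ with $0<|z|<1$, and let $\Delta:=\langle u^+(1),u^-(z)\rangle$. Then there is a prime $p$ such that $\Delta$ contains $u^-(t)$ for all $t$ in a non-zero ideal of $\Z[1/p]$.
\end{Theorem}

We may assume that $z>0$. We fix the following notation for both sections, and allow implied constants to depend on $z$.
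\begin{itemize}
\item Write $z=r/s$ in lowest terms, with $r,s>0$. Let $S$ be the set of primes dividing $s$.
\item For $w\in SL_2(\Z[1/s])$, let $D(w)$ be the least common denominator of the entries of $w$. Thus $D(w)=\prod_{q\in S}\|w\|_q$, where $\|w\|_q$ is the largest $q$-adic absolute value of an entry. We have $D(w^{-1})=D(w)$ and $D(ww')\le D(w)D(w')$.
\item Let $\mathcal T$ be the product, over $q\in S$, of the vertex sets of the Bruhat--Tits trees of the groups $SL_2(\Q_q)$. Let $d_q$ be the graph distance in the $q$th coordinate, and let $o\in\mathcal T$ be the point fixed by $SL_2(\Z)$.
\item Put $D(y,y'):=\prod_{q\in S}q^{d_q(y,y')/2}$ for $y,y'\in\mathcal T$. Then $D(o,wo)=D(w)$.
\item Let $\omega:=u^+(1)u^-(-z)$.
\end{itemize}
The trace of $\omega$ is $2-z$. So $\omega$ is conjugate in $SL_2(\R)$ to a rotation of infinite order. Since $\Delta$ is Zariski dense and not discrete, it is dense in $SL_2(\R)$. The trace of $\omega^k$ has denominator $s^k$, so $D(\omega^k)=s^k$. Note also that $D$ takes only $O((\log x)^{|S|})$ values up to $x$, for $x\ge2$.

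\subsection{Counting elements by their denominators}
Let $F_R(x)$ be the number of $w\in\Delta\cap B_R$ with $D(w)\le x$, and put $F:=F_2$. Clearly $F_R(x)\ll_R x^5$.

\begin{Lemma}\label{Exponent} There is $h>0$ such that $F_R(x)=x^{h+o(1)}$ as $x\to\infty$, for each fixed $R\ge2$.
\end{Lemma}
\begin{proof} By density, finitely many $\Delta$-translates of $B_2$ cover $B_R$. So we may assume that $R=2$.

We first find a finite set $\Sigma\subseteq\Delta$ and $c>0$ such that, for all $a,b\in\Delta\cap B_2$, some $\sigma\in\Sigma$ satisfies
\begin{equation}\label{Separator}
a\sigma b\in B_2\quad\text{and}\quad\|a\sigma b\|_q\ge c\|a\|_q\|b\|_q\ \text{ for all }q\in S.
\end{equation}
Consider the compact space of tuples consisting of $a_\infty,b_\infty\in B_2$ and matrices $a_q,b_q\in M_2(\Q_q)$ of norm $1$, for $q\in S$. The rational matrices $\sigma$ with $a_q\sigma b_q=0$ form a proper subspace of $M_2(\Q)$. Since $\Delta$ is dense, for each tuple there is $\sigma\in\Delta$ with $\|a_\infty\sigma b_\infty\|<2$ and with $a_q\sigma b_q\ne0$ for all $q$. These conditions on the tuple are open, so compactness gives $\Sigma$ and $c$.

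Now let $a,b\in\Delta\cap B_2$, with $D(a)\le x$ and $D(b)\le x'$, and let $w=a\sigma b$ be as in (\ref{Separator}). In each tree, $ao$ lies within bounded distance of the geodesic from $o$ to $wo$. So $w$ and $D(a)$ leave only $O(1)$ possibilities for $ao$. Also, $ao$ determines $a$ up to an element of the finite set $SL_2(\Z)\cap B_4$. Hence there is a constant $C$ with
$$F(Cxx')\ge\frac{F(x)F(x')}{C(\log x)^{|S|}}\qquad(x\ge2,\ x'\ge1).$$
Iterating this with $x$ fixed, and then letting $x\to\infty$, we see that $\log F(x)/\log x$ has a limit $h$.

It remains to show that $h>0$. Let $q\in S$. Then $\omega$ is hyperbolic on the $q$th tree. Choose a $\Delta$-conjugate $\omega'$ of $\omega$ which shares no eigenvector with $\omega$. By ping-pong, $\omega^i$ and $\omega'^i$ freely generate a free group for all large $i$. We can choose such an $i$ so that both elements lie in $B_{1.1}$. The $2^j$ positive words of length $j$ in them lie in $B_{1.1^j}$, so $\gg(2/1.21)^j$ of these words lie in one left translate of $B_{\sqrt2}$. Multiplying on the left by the inverse of one of them, we get $F(C_1^j)\gg(2/1.21)^j$ for some constant $C_1$.\end{proof}

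\begin{Definition} For a finitely supported measure $\mu$ on $\Delta$, put
$$M(\mu):=\max_w\mu(w)D(w)^h.$$
Say that $\mu$ is \emph{$(R,x)$-bounded} if every $w$ in its support has $\|w\|\le R$ and $D(w)\le x$.
\end{Definition}

\begin{Lemma}\label{Convolution} Fix $R\ge2$. If $\mu_1$ and $\mu_2$ are $(R,x)$-bounded, then $M(\mu_1*\mu_2)\le x^{o(1)}M(\mu_1)M(\mu_2)$.
\end{Lemma}
\begin{proof} Fix $w$ and integers $D_1,D_2\le x$. Consider the factorisations $w=ab$ with $a,b\in\Delta\cap B_R$, $D(a)=D_1$ and $D(b)=D_2$. In each tree, the three distances between $o$, $ao$ and $wo$ are now fixed. So the point of the geodesic $[o,wo]$ nearest to $ao$ is fixed, and its distance from $ao$ is $\frac12(d_q(o,ao)+d_q(ao,wo)-d_q(o,wo))$. Hence any two choices $a,a'$ satisfy $D(a^{-1}a')\le D_1D_2/D(w)$.

By Lemma \ref{Exponent}, there are at most $x^{o(1)}(D_1D_2/D(w))^h$ such factorisations. Each contributes at most $M(\mu_1)M(\mu_2)(D_1D_2)^{-h}$ to $(\mu_1*\mu_2)(w)$. There are only $x^{o(1)}$ pairs $(D_1,D_2)$, so the result follows.\end{proof}

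\subsection{Flat measures}
For a measure $\mu$ on $\Delta$, put
$$W_\mu(\rho):=\sup_{\xi,\xi'\in\PP(\C)}\mu\{w:d(w\xi,\xi')\le\rho\}.$$
If $\mu'$ and $\mu''$ are probability measures, and $\mu'$ is supported on $B_R$, then
\begin{equation}\label{Inherit} W_{\mu'*\mu*\mu''}(\rho)\le W_\mu(R^2\rho).\end{equation}

\begin{Lemma}\label{Escape} For all large $x$ there is an $(8,x^3)$-bounded probability measure $\beta_x$ on $\Delta$ with $M(\beta_x)\le x^{o(1)}$ and $W_{\beta_x}(x^{-100})\le x^{-h/3}$.
\end{Lemma}
\begin{proof} Let $A$ be the set counted by $F(x)$, let $N:=|A|$, and put $A(\xi,\xi'):=\{w\in A:w\xi=\xi'\}$. We first show that
\begin{equation}\label{Torus} |A(\xi_1,\xi_1')\cap A(\xi_2,\xi_2')|\le x^{o(1)}\quad\text{whenever }\xi_1\ne\xi_2.\end{equation}
If $w_0$ and $w$ lie in this intersection, then $w_0^{-1}w$ fixes $\xi_1$ and $\xi_2$, and so is determined by its eigenvalue $\lambda$ on $\xi_1$. For fixed $w_0$, these eigenvalues lie in a single field of degree at most $2$ over $\Q$. They are units away from $S$, their valuations above $S$ are $O(\log x)$, and their archimedean absolute values lie in $[\frac14,4]$. Only $O(1)$ of them can have the same valuations. This proves (\ref{Torus}).

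Choose pairs $(\xi_i,\xi_i')$ one after another, for as long as possible, so that $A(\xi_i,\xi_i')$ has at least $\sqrt N$ elements which lie in none of the earlier sets. Put $\pi(w):=\xi_i$ for these elements. For the elements left at the end, choose $\pi(w)$ arbitrarily. At most $\sqrt N$ pairs are chosen, so by (\ref{Torus}) we have
\begin{equation}\label{Light} |\{w\in A(\xi,\xi'):\pi(w)\ne\xi\}|\le\sqrt N\,x^{o(1)}\quad\text{for all }\xi,\xi'.\end{equation}

The matrices $u^+(1)$ and $u^-(z)$ have no common eigenvector. So for $a,b\in A$ we can choose $\sigma=\sigma(a,b)\in\{1,u^+(1),u^-(z)\}$ with $\sigma b\pi(b)\ne\pi(a)$. Let $\beta_x$ be the law of $a\sigma b$, for $a$ and $b$ uniform and independent in $A$. It is $(8,x^3)$-bounded. The uniform measure on $A$ has $M\le x^h/N=x^{o(1)}$, so $M(\beta_x)\le x^{o(1)}$ by Lemma \ref{Convolution}.

Suppose that $a\sigma b\xi=\xi'$. Then either $\xi\ne\pi(b)$ or $\sigma b\xi\ne\pi(a)$. In the first case we apply (\ref{Light}) to $b$, with $a$ and $\sigma$ fixed. In the second we apply it to $a$, with $b$ and $\sigma$ fixed. We obtain
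\begin{equation}\label{Exact}\beta_x\{w:w\xi=\xi'\}\le x^{-h/2+o(1)}\quad\text{for all }\xi,\xi'.\end{equation}

Finally, let $E$ be the set of $w$ in the support of $\beta_x$ with $d(w\xi,\xi')\le x^{-100}$, and fix $w_0\in E$. Suppose that the matrices in $w_0^{-1}E$ have no common eigenvector in $\C^2$. By Burnside's theorem they generate the algebra $M_2(\C)$, so some four products of at most three of them form a basis. These products have denominators at most $x^{18}$, so the determinant of the basis has absolute value at least $x^{-72}$. On the other hand, if $v$ is a unit vector spanning $\xi$, then the linear form $b\mapsto\det(v,bv)$ is $O(x^{-100})$ on each of the four products. Hence the determinant is $O(x^{-100})$, a contradiction. So $w_0^{-1}E$ has a common eigenvector, and (\ref{Exact}) gives $\beta_x(E)\le x^{-h/3}$.\end{proof}

\begin{Proposition}\label{Flat} Let $\eps>0$. There are constants $R$ and $C$ such that, for all small $\eta$, there is a probability measure $\nu$ on $\Delta\cap B_R$ for which $\mu:=\nu*\check\nu$ has the following properties.
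\begin{enumerate}[(i)]
\item $\mu$ is $(R,\eta^{-C})$-bounded, and $M(\mu)\le\eta^{-\eps}$.
\item Every ball of radius $\eta$ in $SL_2(\R)$, for the norm $\|\cdot\|$, has $\mu$-measure at most $\eta^{3-\eps}$.
\end{enumerate}
\end{Proposition}
\begin{proof} Let $\gamma$ be given by Theorem \ref{Flatten}, with $\alpha:=\eps/3$ and $\kappa:=h/1200$. Fix $I\ge0$ with $2^{-I-1}\le\gamma/\kappa$, and fix an integer $m\ge2/\gamma$. Put
$$x_i:=\eta^{-2^{-i}/400},\qquad\beta:=\beta_{x_0}*\dots*\beta_{x_I},\qquad\mu_0:=\beta*\check\beta,\qquad\mu_{j+1}:=\mu_j*\mu_j,$$
and let $\nu:=\mu_m$. The number of factors in $\mu$ is independent of $\eta$, so (i) follows from Lemmas \ref{Convolution} and \ref{Escape}.

We check the subgroup condition of Theorem \ref{Flatten} for the image of $\mu_j$ in $PSL_2(\R)$, where $j\le m$. It is trivial for $\rho\ge\eta^{\gamma/\kappa}$. For smaller $\rho\ge\eta$, choose $i\le I$ with $\eta^{2^{-i}}\le\rho<\eta^{2^{-i-1}}$. A proper closed connected subgroup $J$ is soluble, so it fixes a point $\xi\in\PP(\C)$. An element of $J^{(\rho)}$ in the support of $\mu_{j+1}$ moves $\xi$ by $O(\rho)$. Since $x_i^{-100}=\eta^{2^{-i-2}}$, it follows from (\ref{Inherit}) that, for small $\eta$,
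$$\mu_{j+1}(J^{(\rho)})\le W_{\beta_{x_i}}(x_i^{-100})\le x_i^{-h/3}\le\rho^\kappa.$$

Now $\|\mu_0*P_\eta\|_2\ll\eta^{-3/2}$, and $\|\mu_j*P_\eta\|_2$ is non-increasing in $j$. So Theorem \ref{Flatten} gives $\|\nu*P_\eta\|_2\le\eta^{-\alpha}$. Partition the support of $\nu$ into cells $Q$ by a grid of mesh $\eta$. Then $\sum_Q\nu(Q)^2\ll\eta^3\|\nu*P_\eta\|_2^2$. If $ab^{-1}$ lies in a given ball of radius $\eta$, with $a$ and $b$ in the support of $\nu$, then the cell of either of $a,b$ leaves $O(1)$ choices for the cell of the other. By the Cauchy--Schwarz inequality, the ball has $\mu$-measure $\ll\sum_Q\nu(Q)^2\ll\eta^{3-2\alpha}$. This proves (ii).\end{proof}

\section{Small unipotent elements and the proof of Theorem \ref{Parabolic}}\label{SmallSection}
We retain the notation of Section \ref{CountSection}. In addition:
\begin{itemize}
\item Let $\Lambda:=\langle u^+(1),u^-(r)\rangle\le\Delta\cap SL_2(\Z)$.
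\item Let $K:=s^k$, where $k$ is a large integer.
\item Let $\mathcal Y:=\{y\in\mathcal T:D(o,y)=K\}$.
\end{itemize}
Thus $\mathcal Y$ is a product of spheres, one in each tree. It contains $\omega^ko$, and as an $SL_2(\Z)$-set it is isomorphic to $\PP(\Z/K^2\Z)$.

\subsection{Random elements with a prescribed vertex}
\begin{Lemma}\label{Cantor} There is $\delta_0>\frac12$ such that, for every $X\ge1$, there is a random element $\gamma\in\Lambda$ with $X\le\|\gamma\|\ll X$, for which $\theta(\gamma)$ lies in any given ball of radius $t\ge X^{-2}$ with probability $O(t^{\delta_0})$.
\end{Lemma}
\begin{proof} The matrix $g_n:=u^-(r)u^+(n)$ acts on $[0,1]$ by $x\mapsto(x+n)/(r(x+n)+1)$, with derivative at least $\rho_n:=(r(n+1)+1)^{-2}$. For even $n\ge2$, the images are disjoint subintervals of $[0,1]$. Since $\sum\rho_n^{1/2}$ diverges, we can choose a finite set of even $n\ge2$, and $\delta_0>\frac12$, such that $\sum\rho_n^{\delta_0}=1$ over this set. Choose $n_1,n_2,\dots$ independently with probabilities $\rho_n^{\delta_0}$. Let $\gamma$ be the first product $g_{n_1}\cdots g_{n_j}$, with $j\ge1$, of norm at least $X$.

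Any such product $g$ has positive entries, its second column is the longer one, and its largest entry is at the bottom right. So $\theta(g)=g(0)$, and the interval $g[0,1]$ has length $\asymp\|g\|^{-2}$. The probability that our sequence begins with the letters of $g$ is at most this length to the power $\delta_0$.

Let $X^{-2}\le t\le1$, and stop the sequence instead when the norm first reaches $t^{-1/2}$. The possible stopped products give disjoint intervals of length $\asymp t$, each of probability $O(t^{\delta_0})$, and $\theta(\gamma)$ lies in the one that occurs. A ball of radius $t$ meets $O(1)$ of these intervals.\end{proof}

\begin{Lemma}\label{Prescribed} There are constants $C_0$ and $\delta>\frac12$ such that, for all large $k$ and each $y\in\mathcal Y$, there is a random element $g\in\Delta$ with
$$go=y,\qquad K^{10}\le\|g\|\le K^{C_0},$$
for which $\theta(g)$ lies in any given ball of radius $t\ge K^{-2C_0}$ with probability $O(t^\delta)$.
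\end{Lemma}
\begin{proof} Every element of $SL_2(\Z/K^2\Z)$ is a product of four elementary matrices, and $r$ is invertible modulo $K$. So every such element lifts to an element of $\Lambda$ of norm $O(K^8)$.

Fix $\frac12<\delta<\delta_0$, and take $\gamma$ from Lemma \ref{Cantor} with $X=K^{C_1}$, where $C_1\ge19$ is a constant. Choose $\lambda\in\Lambda$ of norm $O(K^8)$ with $\lambda\omega^ko=\gamma^{-1}y$, and put $g:=\gamma\lambda\omega^k$. Then $go=y$. The powers of $\omega$ are bounded in $SL_2(\R)$, so $\|\gamma^{-1}g\|\le K^9$. Hence $K^{C_1-9}\le\|g\|\le K^{C_0}$, where $C_0:=C_1+10$.

By Lemma \ref{Flags}, $d(\theta(\gamma),\theta(g))\ll K^{18-2C_1}$. So the probability in question is $\ll\max\{t,K^{18-2C_1}\}^{\delta_0}$. This is $O(t^\delta)$ in the required range, provided that $C_1$ is so large that $(2C_1-18)\delta_0\ge2C_0\delta$.\end{proof}

\subsection{The main estimate}
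For $y,y'\in\mathcal Y$ and $C>0$, define
$$Z_C(y,y'):=\sum_w D(y,wy')^{-h},$$
where the sum is over those $w\in\Delta\cap B_2$ with $K^2\le D(y,wy')\le K^C$.

\begin{Proposition}\label{Key} For every $\eps>0$ there is $C$ such that, for all large $k$ and all non-empty $Y\subseteq\mathcal Y$,
$$\frac1{|Y|^2}\sum_{y,y'\in Y}Z_C(y,y')\ge K^{-\eps}.$$
\end{Proposition}
\begin{proof} In this proof, implied constants may depend on $\eps$.

\emph{Step 1: the random model.} For each $y\in Y$, take the random element $g$ of Lemma \ref{Prescribed}. There is a power $X$ of $2$ such that $X/2<\|g\|\le X$ with probability $\gg1/\log K$. The same $X$ works for all $y$ in a subset $Y'$ with $|Y'|\gg|Y|/\log K$. For $y\in Y'$, condition $g$ on this event, and call the result $g_y$. Put $\rho:=X^{-2}$. Then $\theta(g_y)$ lies in any given ball of radius $t\ge\rho$ with probability $O(t^\delta\log K)$.

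Put $L:=K^{\eps/4}$ and $\eta:=X^{-4}$. Since $K^{10}\le X\le2K^{C_0}$, Proposition \ref{Flat} gives constants $R,C$ and a probability measure $\nu$ on $\Delta\cap B_R$ with the following properties: $\mu:=\nu*\check\nu$ is $(R,K^C)$-bounded, $M(\mu)\le L$, and every ball of radius $\eta$ has $\mu$-measure at most $L\eta^3$. We may assume that $L\le\eta^{-1}$.

Choose $y,y'$ uniformly and independently in $Y'$. Then choose $g,g',a,a'$ independently, with the laws of $g_y$, $g_{y'}$, $\nu$ and $\nu$. Put
$$m:=aa'^{-1},\qquad w:=gmg'^{-1}=(ga)(g'a')^{-1}.$$
Then $m$ has law $\mu$, and $D(m)=D(y,wy')$. Let $\mathcal E$ be the event that $w\in B_2$ and $D(m)\ge K^2$.

\emph{Step 2: a lower bound.} The elements $ga$ and $g'a'$ are independent and identically distributed in $B_{RX}$. This set is covered by $O(X^2)$ right translates of $B_{\sqrt2}$. By the Cauchy--Schwarz inequality, the two elements lie in the same translate with probability $\gg\rho$, and then $w\in B_2$. On the other hand,
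$$\Pr(D(m)<K^2)\le F_R(K^2)L\eta^3\ll K^{10}X^{-8}\le X^{-7}.$$
Hence
\begin{equation}\label{Lower}\Pr(\mathcal E)\gg\rho.\end{equation}

\emph{Step 3: an upper bound.} Now fix $y$ and $y'$. For $u\in SL_2(\R)$ and $c>0$, put
$$n_c(u):=\Pr\big(d(\theta(g),u\theta(g'))\le c\rho\big).$$
For $v\in\Delta\cap B_2$, let $p(v)$ be the probability that $\mathcal E$ holds and $w=v$. If $w=v$ then $g^{-1}vg'\in B_R$. So by Lemma \ref{Flags} there is a constant $c$ with
$$p(v)\le L\,D(y,vy')^{-h}\,n_c(v).$$
By the Cauchy--Schwarz inequality,
\begin{equation}\label{CS}
\Big(\sum_vp(v)\Big)^2\le Z_C(y,y')\sum_vp(v)^2D(y,vy')^h\le L\,Z_C(y,y')\,\E\big[1_{w\in B_2}\,n_c(w)\big].
\end{equation}

To bound the last expectation, fix $g$ and $g'$. Suppose that $m\in B_R$ and $w\in B_2$, and let $x\in SL_2(\R)$ satisfy $\|x-m\|\le\eta$. Put $u:=gxg'^{-1}$. Then $\|u-w\|\le X^2\eta=\rho$ and $x\in B_{R+1}$. So $u\in B_3$, and for a larger constant $c'$ we have both $n_c(w)\le n_{c'}(u)$ and $d(\theta(g),u\theta(g'))\le c'\rho$.

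Average over these $x$, which form a set of Haar measure $\asymp\eta^3$, and then over $m$. Each $x$ is within $\eta$ of a set of $m$ of measure at most $L\eta^3$. Since the map $x\mapsto u$ preserves Haar measure, we get
$$\E\big[1_{w\in B_2}\,n_c(w)\,\big|\,g,g'\big]\ll L\int_{B_3}n_{c'}(u)\,1_{d(\theta(g),u\theta(g'))\le c'\rho}\,du.$$
Averaging over $g$ and $g'$, and using Lemma \ref{Marstrand}, we obtain
$$\E\big[1_{w\in B_2}\,n_c(w)\big]\ll L\int_{B_3}n_{c'}(u)^2\,du\ll L(\log K)^2\rho^2.$$
So (\ref{CS}) gives $\Pr(\mathcal E\mid y,y')^2\ll L^2(\log K)^2\rho^2Z_C(y,y')$.

Average this over $y,y'\in Y'$ and compare with (\ref{Lower}). The mean of $Z_C$ on $Y'\times Y'$ is $\gg L^{-2}(\log K)^{-2}$. Hence its mean on $Y\times Y$ is $\gg K^{-\eps/2}(\log K)^{-4}$, and the result follows.\end{proof}

We apply Proposition \ref{Key} twice: first with $Y=\mathcal Y$, and then with $|Y|=1$.

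\begin{Proposition}\label{Maximal} We have $h\ge2$.\end{Proposition}
\begin{proof} Let $y$ be uniform in $\mathcal Y$, and fix $x\in\mathcal T$. The coordinates of $y$ are independent. In the $q$th tree, the geodesics from $o$ to $y$ and from $o$ to $x$ share exactly $i$ edges with probability at most $q^{-i}$. In that case $d_q(y,x)=d_q(o,y)+d_q(o,x)-2i$. There are $O(\log K)$ values of $i$, so
$$\E\,D(y,x)^{-1}\le K^{-1+o(1)}D(o,x)^{-1}.$$
Applying this twice, for independent $y$ and $y'$, we get
\begin{equation}\label{Mean}\E\,D(y,wy')^{-1}\le K^{-2+o(1)}D(w)^{-1}\quad\text{for all }w\in\Delta.\end{equation}

Suppose that $h<2$, and put $\eps:=\min\{h,2-h\}$. We claim that
$$\E\,D(y,wy')^{-h}\le K^{-2\eps+o(1)}D(w)^{-h}.$$
For $h\le1$ this follows from (\ref{Mean}) and Jensen's inequality. For $h>1$ it follows from (\ref{Mean}) and the bound $D(y,wy')\ge D(w)/K^2$.

Let $C$ be as in Proposition \ref{Key}. Only elements with $D(w)\le K^{C+2}$ contribute to $Z_C$. By Lemma \ref{Exponent}, the sum of $D(w)^{-h}$ over such elements of $\Delta\cap B_2$ is $K^{o(1)}$. So $\E Z_C(y,y')\le K^{-2\eps+o(1)}$, contrary to Proposition \ref{Key}.\end{proof}

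\begin{proof}[Proof of Theorem \ref{Parabolic}] Let $b:=\diag(K,K^{-1})$, so that $y:=bo\in\mathcal Y$ and $D(y,wy)=D(b^{-1}wb)$. Apply Proposition \ref{Key} with $Y=\{y\}$ and $\eps=\frac12$. We have $h\ge2$, and $D$ takes only $K^{o(1)}$ values up to $K^C$. So there is an integer $D_0\ge K^2$ such that at least $D_0^2/K$ elements $w\in\Delta\cap B_2$ have $D(b^{-1}wb)=D_0$. Now
$$b^{-1}wb=\begin{pmatrix}w_{11}&K^{-2}w_{12}\\K^2w_{21}&w_{22}\end{pmatrix},$$
so these elements have $w_{12}\in K^2D_0^{-1}\Z$ and $w_{22}\in D_0^{-1}\Z$. Hence there are only $O(D_0^2/K^2)$ possibilities for the second column of $w$, and $\gg K$ of our elements have the same second column.

If $w$ and $w'$ have the same second column, then $w^{-1}w'=u^-(t)$ for some $t$, and here $|t|\le4$. Letting $k\to\infty$, we see that the group $T:=\{t:u^-(t)\in\Delta\}\le\Z[1/s]$ has infinitely many elements in $[-4,4]$. So for some $p\in S$, the $p$-adic valuations of the elements of $T$ are not bounded below. Multiplying by integers, we find that $T$ contains numbers $rn/p^j$, with $n$ prime to $p$ and $j$ arbitrarily large. Since $r\in T$, it follows that $T$ contains $r\Z[1/p]$.\end{proof}

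\section{Long root elements and the proof of Theorem \ref{ArithTheorem}}\label{ArithSection}
Throughout this section, $H$ satisfies the hypotheses of Theorem \ref{ArithTheorem}. We use the notation of Section \ref{AlgSection}.

\begin{Lemma}\label{OneRoot} For some prime $p$, there is a full long root element.\end{Lemma}
\begin{proof} The Lie algebra of the closure of $H$ in $G(\R)$ is non-zero and $\Ad(H)$-invariant. Since $H$ is Zariski dense, this closure is open.

Let $\exp X\in H$ be a long root element. The regular function $g\mapsto\beta(X,\Ad(g)X)$ is non-zero, and vanishes at the identity. So there is $g\in H$ such that $Y:=\Ad(g)X$ satisfies $0<|\beta(X,Y)|<1$. By (L1), $\varphi_Y^{-1}(H)$ contains $u^+(1)$ and $u^-(z)$, where $z:=\beta(X,Y)$. By Theorem \ref{Parabolic}, $Y$ is full for some prime $p$.\end{proof}

Fix this prime $p$, and let $\mathcal N$ be the set of full long root elements. It is invariant under $\Ad(H)$ and under multiplication by $\Q^\times$. If $X,Y\in\mathcal N$ are opposite, then Theorem \ref{RV}, applied to $SL_2$, shows that
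\begin{equation}\label{RootSL2}\varphi_Y^{-1}(H)\text{ contains a subgroup of finite index in }SL_2(\Z[1/p]).\end{equation}

\begin{Lemma}\label{AllRoots} Every long root element of $\g$ is full.\end{Lemma}
\begin{proof} Let $E$ be the group generated by the elements $\exp X$, for $X\in\mathcal N$. We first show that $E$ preserves $\mathcal N$. Let $X,Y\in\mathcal N$. If they are opposite, then $\Ad(\exp X)Y$ is a nilpotent element of the image of $\mathfrak{sl}_2(\Q)$ under the differential of $\varphi_Y$, so it is full by (\ref{RootSL2}). If not, then it is full by (L2) and Lemma \ref{Full}.

Now fix $X\in\mathcal N$. Since $H$ is Zariski dense, $\mathcal N$ is Zariski dense in the variety of long root elements. In particular, we can choose $\varphi$ so that $X^-\in\mathcal N$. Let $Y=z\Ad(u)X^-$ be any element of $\mathcal N$ opposite to $X$. Then $E$ contains $\varphi(SL_2(\Q))$ and $\varphi_Y(SL_2(\Q))$. So it contains
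$$u\,a(t)\,u^{-1}a(t)^{-1}\in U_X(\Q)\qquad\text{for all }t\in\Q^\times.$$
If $v$ is the image of $u$ in $U_X(\Q)/\exp\g_2\cong\g_1$, then the image of this element is $(1-t)v$. By Zariski density, the vectors $v$ which arise in this way span $\g_1$. Since $\exp\g_2\le E$, it follows that $U_X(\Q)\le E$.

By (L1), every long root element opposite to $X$ now lies in $\mathcal N$. Since $\mathcal N$ spans $\g$, every long root element is opposite to some $X\in\mathcal N$. The result follows.\end{proof}

\begin{proof}[Proof of Theorem \ref{ArithTheorem}] Let $X$ be any long root element, let $v\in\g_1$, and put $u:=\exp v$. By Lemma \ref{AllRoots}, we may apply (\ref{RootSL2}) with $Y=X^-$ and with $Y=\Ad(u)X^-$. So there is $j\ge1$ such that $a(p^j)$ and $u\,a(p^j)\,u^{-1}$ lie in $H$. Hence $H$ contains
$$u\,a(p^j)\,u^{-1}a(p^j)^{-1}=\exp((1-p^j)v).$$
Conjugating by powers of $a(p^j)$ shows that $v$ is full. By Lemma \ref{Full}, every rational element of the Lie algebra of $U_X$ is full.

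Let $T$ be a maximal $\Q$-split torus containing the image of the cocharacter $a$. The relative Weyl group acts irreducibly, so the conjugates of $a$ span the rational cocharacter space of $T$. These conjugates include $a^{-1}$. So each relative root pairs positively with some conjugate of $a$, and its root space lies in the Lie algebra of $U_{X'}$ for the corresponding conjugate $X'$ of $X$. Thus every rational element of every relative root space is full.

By Lemma \ref{Full}, $H$ contains subgroups of finite index in $U^+(\Z[1/p])$ and $U^-(\Z[1/p])$, where $U^\pm$ are the unipotent radicals of two opposite minimal parabolic $\Q$-subgroups containing $T$. Theorem \ref{RV} completes the proof.\end{proof}

\section{The proof of Theorems \ref{SLTheorem}, \ref{MainTheorem} and \ref{RankOneTheorem}}\label{ProofSection}
We begin with two lemmas. In both, $G(\Q)$ is assumed to contain a long root element.

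\begin{Lemma}\label{Contains} Suppose that $\Gamma\le G(\Q)$ contains a subgroup of finite index in $G(\Z[1/p])$, for some prime $p$. Then $\Gamma$ is Zariski dense. It contains a long root element, and an element of infinite order whose powers are bounded in $G(\R)$.
\end{Lemma}
\begin{proof} The first claim follows from Borel's density theorem. For the others, note that $\varphi^{-1}(\Gamma)$ contains a subgroup of finite index in $SL_2(\Z[1/p])$. So it contains non-trivial powers of $u^+(1)$ and of $\left(\begin{smallmatrix}0&-1\\1&1/p\end{smallmatrix}\right)$. The second matrix is conjugate in $SL_2(\R)$ to a rotation of infinite order.\end{proof}

\begin{Lemma}\label{Dense} Let $\Gamma$ be as in Lemma \ref{Contains}, and suppose that $H\le\Gamma$ meets every conjugacy class of $\Gamma$. Then $H$ is Zariski dense in $G$.
\end{Lemma}
\begin{proof} Let $J$ be the identity component of the Zariski closure of $H$. Choose a maximal torus $T_0$ of $J$ defined over $\Q$, and a number field $F$ over which $T_0$ splits. Apply Theorem \ref{Generic} over $F$ to the finitely generated group $\Gamma\cap G(\Z[1/p])$. Some $\Gamma$-conjugate of the resulting element lies in $H$. So $J$ contains a maximal torus $T$ of $G$, defined over $\Q$, for which the image of $\mathrm{Gal}(\overline\Q/F)$ contains the Weyl group of $G$.

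Write $T=xT_0x^{-1}$, with $x\in J(\overline\Q)$. Since $T_0$ is split over $F$, an element $\sigma$ of the Galois group acts on the characters of $T$ through $x^{-1}\sigma(x)\in N_J(T_0)$. So $J$ and $G$ have the same Weyl group. The reflections in the Weyl group of $J$ correspond to those pairs $\pm\alpha$ for which $J$ contains both root groups. Hence $J$ contains all root groups of $G$, and $J=G$.\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}] By Theorem \ref{ArithTheorem}, $\Gamma$ satisfies the hypothesis of Lemma \ref{Contains}. Suppose that $H\le\Gamma$ meets every conjugacy class of $\Gamma$. By Lemmas \ref{Contains} and \ref{Dense}, $H$ is Zariski dense, contains a long root element, and is not discrete in $G(\R)$. So Theorem \ref{ArithTheorem} applies to $H$. In particular, $H\cap G(\Z)$ has finite index in $G(\Z)$.

Let $\overline H\le\overline\Gamma$ be the closures of $H$ and $\Gamma$ in $G(\mathbb A_f)$. They are open, by Theorem \ref{Open}. Let $P$ be the set of primes $q$ for which $\Gamma$ is unbounded in $G(\Q_q)$, and let $q\in P$. By Theorem \ref{Open}, $\Gamma$ is dense in $G(\Q_q)$. So it contains an element whose characteristic polynomial is not $q$-integral. Then so does $H$, and hence $H$ is also unbounded in $G(\Q_q)$. Therefore $\overline H$ projects onto $G(\Q_q)$. Its intersection with $G(\Q_q)$ is then an open normal subgroup of $G(\Q_q)$, so $G(\Q_q)\le\overline H$.

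Thus $\overline H$ contains the restricted product $G_P$ of the groups $G(\Q_q)$, for $q\in P$. For $q\notin P$, the projection of $\overline\Gamma$ to $G(\Q_q)$ is compact. For almost all such $q$ it contains $G(\Z_q)$, which is a maximal compact subgroup, and so it equals $G(\Z_q)$. Hence $\overline\Gamma/G_P$ is compact, and the open subgroup $\overline H$ has finite index in $\overline\Gamma$.

Let $O:=\overline H\cap\prod_qG(\Z_q)$. This subgroup is open, so $\overline H=OH$ and $\Gamma\cap\overline H=(\Gamma\cap O)H$. Since $\Gamma\cap O\le G(\Z)$, we get
$$|\Gamma:H|\le|\overline\Gamma:\overline H|\cdot|\Gamma\cap\overline H:H|\le|\overline\Gamma:\overline H|\cdot|G(\Z):H\cap G(\Z)|<\infty.$$
By Jordan's theorem, $H=\Gamma$. So $\Gamma$ is IG.

Finally, $G(\Q)$ and the subgroups of finite index in $G(\Z[1/m])$, for $m\ge2$, satisfy the hypotheses of the theorem by Lemma \ref{Contains}.\end{proof}

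\begin{proof}[Proof of Theorem \ref{SLTheorem}] A subring $R\ne\Z$ of $\Q$ contains $\Z[1/p]$ for some prime $p$. So the result follows from Lemma \ref{Contains} and Theorem \ref{MainTheorem}.\end{proof}

\begin{proof}[Proof of Theorem \ref{RankOneTheorem}] In Part 1, if $\Gamma$ is not discrete then it is IG by Theorem \ref{MainTheorem}. If $\Gamma$ is discrete, then its image modulo the centre of $G$ acts on the boundary of the symmetric space as a non-elementary convergence group. This image is not IG, by \cite{Gel}. Quotients of IG groups are IG, so $\Gamma$ is not IG either.

For Part 2, virtually soluble groups are IG by \cite{Wie}. Every other subgroup of $SL_2(\Q)$ is Zariski dense, and every non-trivial unipotent element of $SL_2(\Q)$ is a long root element. So Part 1 applies.\end{proof}

\end{document}
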